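\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks,citecolor=blue,linkcolor=red]{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\fD}{\mathfrak{D}}
\newcommand{\fN}{\mathfrak{N}}
\newcommand{\hF}{h_{\mathrm{Fal}}}
\DeclareMathOperator{\covol}{covol}
\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\Spec}{Spec}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{thm*}{Theorem}

\title[Curves of small height]{Curves of linear height in every genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

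\begin{document}

\begin{abstract}
The Faltings height of a curve of genus $g$ and the self-intersection of its admissible canonical bundle have lower bounds linear in $g$, while in the classical families both grow like $g\log g$. We prove that
\begin{enumerate}
\item for every $g\geq 2$ there is a curve of genus $g$ over $\Q$ whose Faltings height, logarithmic discriminant and logarithmic conductor are $O(g)$, so that the least self-intersection in genus $g$ has order exactly $g$;
\item the finite \'etale covers of a regular arithmetic surface over $\Z$ with a section have a uniform spectral gap, and in a Galois tower of such covers the ratio of height to genus converges.
\end{enumerate}
\end{abstract}

\maketitle

\section{Introduction}
Let $X$ be a smooth projective geometrically connected curve of genus $g\geq 2$ over $\Q$, with minimal regular model $\cX$. The integral differentials $H^0(\cX,\omega_\cX)$ form a Euclidean lattice for the norm
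\[\|\xi\|^2=\int_{X(\C)}|\xi|^2,\qquad\text{where }|\xi|^2=\tfrac i2\,\xi\wedge\bar\xi .\]
The \emph{Faltings height} of $X$ over $\Q$ is
\[h(X)\overset{\text{def}}{=}-\log\covol H^0(\cX,\omega_\cX).\]
Working over a field of semistable reduction and dividing by its degree gives the stable height $\hF(X)\leq h(X)$. We also consider the minimal discriminant $\fD(X)$, the conductor $\fN(X)$ of the Jacobian, and Zhang's admissible self-intersection $\omega_a^2(X)$ \cite{Zha93}, again divided by the degree of the field. Both $\hF$ and $\omega_a^2$ are defined for all curves over $\overline\Q$.

How small can these invariants be when $g$ is large? The known lower bounds are linear. Bost \cite{Bos96} (see also the appendix of \cite{GR14}) and Wilms \cite[Corollary 1.2]{Wil26b} proved, respectively, that
\begin{equation}\label{e-lower}
\hF(X)\geq-\frac g2\log(2\pi^2)\qquad\text{and}\qquad \omega_a^2(X)>\frac g2-\frac{13}{10}\log g .
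\end{equation}
Mestre \cite{Mes86} deduced $\fN(X)>10^g$ from the expected analytic properties of the $L$-function. In the classical families, however, the height has order $g\log g$; see \cite{May14} for modular curves and \cite{Wil26a} for $y^2=x^n-1$. No family of hyperelliptic curves can do better \cite[Corollary 1.2]{Wil26b}.

For conductors, Venkatesh asked whether the factor $\log g$ can be removed along some sequence of curves. Keller and Pagano answered this in their recent preprint \cite[Theorems 1.1 and 1.3]{KP26}.

\begin{thm*}[Keller--Pagano]
There is a regular projective arithmetic surface $\cS$ over $\Z$, with a section and with generic fibre of genus $g_0\geq2$, that has a tower of connected finite \'etale Galois covers $\cS_n\to\cS$ of degrees $2^n$, $n\geq0$. The generic fibres $S_n$ satisfy $\log\fN(S_n)=O(g(S_n))$.
\end{thm*}

\noindent Chenal \cite{Che26} independently constructed a surface with such a tower. The curves $S_n$ occur only in the genera $1+2^n(g_0-1)$. Moreover, a bound for the conductor is not known to imply a comparable bound for the height: that would be an inequality of Szpiro type. Our main result bounds the height, and does so in every genus.

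\begin{theorem}\label{mt-1}
There is an absolute constant $C$ such that for every $g\geq2$ there is a curve $X$ of genus $g$ over $\Q$, with a rational point, satisfying
\[\max\left\{h(X),\ \hF(X),\ \omega_a^2(X),\ \log\fD(X),\ \log\fN(X)\right\}\leq Cg .\]
\end{theorem}

\noindent Together with \eqref{e-lower} and Proposition \ref{p-noether} below, this gives
\begin{equation}\label{e-order}
\inf_{X}\ \omega_a^2(X)\asymp g\qquad\text{and}\qquad \inf_X\left(\hF(X)+\frac g2\log(2\pi^2)\right)\asymp g,
\end{equation}
whether $X$ runs over the curves of genus $g$ over $\Q$ or over $\overline\Q$. To our knowledge, no upper bound $o(g\log g)$ had been proved for these infima, even along a sequence of genera. We have not computed $C$, which is very large.

By \cite[Theorem 5.6]{Zha93}, the essential minimum of the N\'eron--Tate height on a curve, embedded in its Jacobian by a $(2g-2)$-th root of the canonical class, is comparable to $\omega_a^2/g$. So the genus-independent threshold in the Bogomolov conjecture found in \cite{Wil26b} cannot be replaced by one tending to infinity with $g$. Under Mestre's hypotheses, Theorem \ref{mt-1} also shows that the least value of $\log\fN$ in genus $g$ has order $g$.

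The curves in Theorem \ref{mt-1} are double covers $z^2=f$ of the curves $S_n$. From \cite{KP26} we use only the existence of the tower. We bound heights by expanding differentials along a section, a form of Bost's slope method \cite{Bos01,BC22}. The difficulty is to prescribe the number of branch points exactly while keeping $f$ bounded independently of $n$, since a function of size polynomial in $g$ would bring back the factor $\log g$. We find $f$ by combining the first inequality of \eqref{e-lower} with a theorem of Keevash and Long on codes with a forbidden distance.

Our second result concerns the \'etale covers themselves. We give $Y(\C)$ its hyperbolic metric, and write $\Delta_Y$ for the Laplacian and $\lambda_1(Y)$ for its first positive eigenvalue.

\begin{theorem}\label{mt-2}
Let $\cS$ be any regular projective arithmetic surface over $\Z$ with a section and with generic fibre of genus at least $2$.
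\begin{enumerate}
\item There is $c=c(\cS)>0$ such that $\lambda_1(Y)\geq c$ for the generic fibre $Y$ of every connected finite \'etale cover of $\cS$.
\item Let $Y_n$ be the generic fibres in an infinite tower of connected finite \'etale Galois covers of $\cS$. Then the limits
\[\lim_{n\to\infty}\frac{\log\det(\Delta_{Y_n})}{g(Y_n)}\qquad\text{and}\qquad\lim_{n\to\infty}\frac{h(Y_n)}{g(Y_n)}\]
exist and are finite.
\end{enumerate}
\end{theorem}

\noindent Thus the towers of \cite{KP26,Che26} are expander families, and by \cite{YY80} their gonality over $\C$ grows linearly in the genus. Part (1) adapts the way Bost \cite{Bos99} uses the Hodge index theorem to show that certain arithmetic surfaces are simply connected. Part (2) is an analogue of the Brauer--Siegel theorem for unramified towers of number fields \cite{TV02}.

\subsection*{Notations.} We write $A\prec B$ if $A\leq CB$, and $A\asymp B$ if both $A\prec B$ and $B\prec A$. The constant $C$ may change from line to line. It may depend on $\cS$ and on auxiliary objects fixed on $\cS$, but never on the cover of $\cS$ under consideration. Any further dependence is shown by a subscript.

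\subsection*{Plan of the paper.} Section \ref{s-pre} collects the results that we quote, shows that $h$ controls the other four invariants, and proves a lower bound for covolumes of lattices of differentials. Theorem \ref{mt-2} is proved in Section \ref{s-mt2}. Section \ref{s-mt1}, which is independent of Section \ref{s-mt2}, constructs the curves of Theorem \ref{mt-1}.

\section{Preliminary}\label{s-pre}

\subsection{Models and heights}
An \emph{arithmetic surface} is an integral projective flat $\Z$-scheme $\cX$ whose generic fibre $X$ is a smooth geometrically connected curve, here always of genus at least $2$. If $\cX$ is a local complete intersection, its relative dualizing sheaf $\omega_\cX$ is invertible, and we put $h(\cX)=-\log\covol H^0(\cX,\omega_\cX)$.

For a proper birational morphism $\cX'\to\cX$ with $\cX'$ regular, the trace map gives $H^0(\cX',\omega_{\cX'})\subset H^0(\cX,\omega_\cX)$, with equality if $\cX$ is regular. Apply this to resolutions of $\cX$ and of the base change of the minimal model to a field of semistable reduction. With \eqref{e-lower} we get
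\begin{equation}\label{e-compare}
-\frac g2\log(2\pi^2)\leq\hF(X)\leq h(X)\leq h(\cX),
\end{equation}
and $h(X)=h(\cX)$ for regular $\cX$.

\subsection{The Noether formula}
For a regular model $\cX$ put $\fD(\cX)=\prod_pp^{-\mathrm{Art}_p(\cX)}$, where $\mathrm{Art}_p$ is the Artin conductor. For the minimal model this is $\fD(X)$. Suppose that $X(\Q)\neq\emptyset$. Then $-\mathrm{Art}_p(\cX)=\mathrm{ord}_p\,\fN(X)+m_p-1$, where $m_p$ is the number of geometric components of the fibre at $p$ \cite[Proposition 1]{Liu94}. Hence
\begin{equation}\label{e-cond}
1\leq\fN(X)\leq\fD(X).
\end{equation}
The arithmetic Noether formula \cite{Fal84,MB89}, extended to regular models by Saito \cite{Sai88}, reads
\begin{equation}\label{e-noether}
12h(X)=\overline\omega_{\cX,\mathrm{Ar}}^{\,2}+\log\fD(\cX)+\delta(X(\C))-4g\log2\pi .
\end{equation}
Here $\omega_\cX$ carries the Arakelov metric and $\delta$ is Faltings' invariant. Wilms \cite[Corollary 1.2]{Wil17} proved that $\delta>-2g\log(2\pi^4)$. We record a standard consequence.

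\begin{proposition}\label{p-noether}
Every curve of genus $g\geq2$ over $\overline\Q$ satisfies
\[\omega_a^2(X)\leq12\hF(X)+6g\log(2\pi^2).\]
If $X$ is defined over $\Q$ and has a rational point, then
\[\omega_a^2(X)+\log\fD(X)\leq12h(X)+6g\log(2\pi^2).\]
\end{proposition}

\begin{proof}
Let $K$ be a number field over which $X$ has a stable model $\cX_{\rm st}$. By \cite[Theorem 5.5]{Zha93}, $[K:\Q]\,\omega_a^2(X)\leq\overline\omega_{\cX_{\rm st},\mathrm{Ar}}^{\,2}$. The first claim follows from the Noether formula over $K$ and the bound for $\delta$. By \eqref{e-noether}, the second claim follows once we show that the minimal model $\cX$ satisfies
\begin{equation}\label{e-basechange}
\overline\omega_{\cX_{\rm st},\mathrm{Ar}}^{\,2}\leq[K:\Q]\,\overline\omega_{\cX,\mathrm{Ar}}^{\,2}.
\end{equation}

Let $\cX'$ be the normalization of $\cX\otimes\cO_K$, and let $\cT$ be a regular model dominating $\cX'$ and $\cX_{\rm st}$. Let $L$ and $L_0$ be the pullbacks to $\cT$ of $\omega_\cX$ and $\omega_{\cX_{\rm st}}$. Both have non-negative degree on vertical curves. Write $L=L_0(V_+-V_-)$, where $V_\pm$ are effective vertical divisors without common components.

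We have $L_0\subset\omega_\cT$ everywhere, and $\omega_\cT\subset L$ away from the curves contracted by $\cT\to\cX'$. So $V_-$ is contracted, and $L\cdot V_-=0$. Therefore
\[0\leq L_0\cdot V_-=-V_+\cdot V_-+V_-^2\leq V_-^2 .\]
The intersection form on contracted curves is negative definite, so $V_-=0$. The two metrics agree, hence $\overline L^2-\overline L_0^2=(L+L_0)\cdot V_+\geq0$. This is \eqref{e-basechange}.
\end{proof}

\subsection{Determinants of Laplacians}
Write $Y(\C)=\Gamma\backslash\HH$, and let $p_\tau$ be the heat kernel of $\HH$. Put
\begin{equation}\label{e-G}
G_Y(\tau)=\int_{\Gamma\backslash\HH}\sum_{\sigma\in\Gamma\setminus\{1\}}p_\tau(x,\sigma x)\,dx=\sum_{j\geq0}e^{-\tau\lambda_j(Y)}-\Area(Y)\,p_\tau(o,o),
\end{equation}
where $o\in\HH$ is arbitrary. The zeta-regularized determinant satisfies
\begin{equation}\label{e-det}
\log\det(\Delta_Y)=E\cdot\Area(Y)+\gamma-\int_0^1G_Y(\tau)\frac{d\tau}\tau-\int_1^\infty\big(G_Y(\tau)-1\big)\frac{d\tau}\tau ,
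\end{equation}
with $\gamma$ Euler's constant and $E$ an absolute constant; see \cite{Sar87,Nau23}. It is related to the height by the arithmetic Riemann--Roch theorem \cite{Del87,Sai88,GS92}.

\begin{theorem}[Deligne, Saito, Gillet--Soul\'e]\label{t-RR}
There are absolute constants $a_1,a_2$ such that for every regular arithmetic surface $\cY$ with a section,
\[12h(Y)+6\log\frac{\det(\Delta_Y)}{\Area(Y)}=\overline\omega_{\cY,\mathrm{hyp}}^{\,2}+\log\fD(\cY)+a_1g(Y)+a_2,\]
where $\omega_\cY$ carries the hyperbolic metric.
\end{theorem}

\subsection{The Hodge index theorem}
An arithmetic divisor on a regular arithmetic surface $\cY$ is a pair $(D,\psi)$. Here $D$ is a divisor with real coefficients, and $\psi$ is a Green function for $D$, invariant under complex conjugation. We normalize it so that $\mu=dd^c\psi+\delta_D$ is smooth, with $dd^c=\frac i{2\pi}\partial\bar\partial$. For a smooth invariant real function $u$,
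\begin{equation}\label{e-change}
(D,\psi+u)^2=(D,\psi)^2+\int_{Y(\C)}u\,\mu-\frac1{8\pi}\int_{Y(\C)}|\nabla u|^2 .
\end{equation}
The next result is from \cite{Fal84,Hri85}; see \cite[Section 5]{Bos99} for general Green functions.

\begin{theorem}[Faltings, Hriljac]\label{t-hodge}
If $D$ has degree zero on $Y$, then $(D,\psi)^2\leq0$.
\end{theorem}

\subsection{Lattice points and codes}
Vaaler \cite{Vaa79} proved that every $n$-dimensional linear subspace of $\R^k$ meets the cube $[-\frac12,\frac12]^k$ in a set of volume at least $1$. Let $L\subset\R^k$ be a lattice of rank $n$. By averaging, some translate of $[-\frac T2,\frac T2]^k\cap L_\R$ contains at least $T^n/\covol L$ points of $L$. Subtracting one of these points from all of them gives
\begin{equation}\label{e-cube}
\#\big(L\cap[-T,T]^k\big)\geq\frac{T^n}{\covol L}.
\end{equation}

The \emph{Hamming distance} between two words is the number of positions in which they differ. We need the case $\epsilon=1/5$ of \cite[Theorem 3]{KL17}, which sharpens a theorem of Frankl and R\"odl. It is essential for us that $\delta_0$ does not depend on $q$.

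\begin{theorem}[Keevash--Long]\label{t-KL}
There is an absolute constant $\delta_0>0$ with the following property. Let $q\geq3$, and let $w$ be an integer with $N/5<w<4N/5$. Among any set of more than $q^{(1-\delta_0)N}$ words of length $N$ over an alphabet of size $q$, two are at Hamming distance exactly $w$.
\end{theorem}

\subsection{Expansions along a section}\label{ss-exp}
From now on $\cS$ is a regular arithmetic surface with a section $s$, and its generic fibre $S$ has genus $g_0\geq2$. The surface is smooth along $s$, and the conormal bundle of $s$ is trivial because $\Z$ is principal. Lift a generator of it to a function $t$ on an affine neighbourhood of $s$. Then the completion of $\cS$ along $s$ has ring $\Z[[t]]$, and $dt$ generates $\omega_\cS$ there. Fix $r>0$ and a closed coordinate disc $U=\{|t|\leq2r\}$ around $s$ in $S(\C)$.

Let $\pi:\cY\to\cS$ be a connected finite \'etale cover of degree $N$. By Minkowski's theorem $\Spec\Z$ is simply connected. Hence
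\[F=\pi^*s=s_1+\dots+s_N\]
is a sum of disjoint sections, and $\pi$ identifies the completion along each $s_i$ with the completion along $s$. In particular $Y$ is geometrically connected, of genus $1+(g_0-1)N$. The preimage of $U$ consists of disjoint discs $U_1,\dots,U_N$ centred at $s_1,\dots,s_N$, each with coordinate $t$.

At every $s_i$, a section of $\cO_\cY(dF)$ has an expansion in $t^{-d}\Z[[t]]$, and a section of $\omega_\cY(dF)$ has an expansion in $t^{-d}\Z[[t]]\,dt$. We use the same symbol for an object on $\cS$ and for its pullback to $\cY$.

\begin{proposition}\label{p-covol}
For $d\geq0$, give $H^0(\cY,\omega_\cY(dF))$ the norm
\[\|\eta\|_d^2=\sum_{i=1}^N\int_{U_i}|t^d\eta|^2 .\]
Then every subgroup $\Lambda$ satisfies $-\log\covol(\Lambda,\|\cdot\|_d)\prec_dN$. In particular,
\begin{equation}\label{e-hY}
h(Y)\prec N .
\end{equation}
\end{proposition}

\begin{proof}
Put $k=2g_0-1+d$. Send $\eta$ to the first $k$ Taylor coefficients of $t^d\eta/dt$ at all the $s_i$. This maps $\Lambda$ into $\Z^{kN}$. The map is injective, because $\omega_Y(dF)$ has degree $(k-1)N<kN$. The powers of $t$ are orthogonal on $U$, so the operator norm of the map is at most some $C_d\geq1$.

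A subgroup of $\Z^{kN}$ has covolume at least $1$, since its Gram determinant is a positive integer. Thus $\covol\Lambda\geq C_d^{-kN}$. For \eqref{e-hY}, take $d=0$ and use $\|\eta\|\geq\|\eta\|_0$.
\end{proof}

\section{Proof of Theorem \ref{mt-2}}\label{s-mt2}
We keep the notation of Subsection \ref{ss-exp}. Choose a smooth cutoff $\chi(|t|)$, equal to $1$ near $t=0$ and supported in the interior of $U$. Then $\psi=-\chi(|t|)\log|t|^2$ is an invariant Green function for $s$. The form $\mu=dd^c\psi+\delta_s$ is supported in $U$ and has total mass $1$. Let $\psi_i$ and $\mu_i$ be the copies of $\psi$ and $\mu$ supported in $U_i$, and set
\[\kappa=\max\{1,-(s,\psi)^2\}.\]

\begin{lemma}\label{l-poincare}
Let $u$ be a smooth real function on $Y(\C)$. Put $u_i=\int u\,\mu_i$ and $\bar u=\frac1N\sum_iu_i$. Then
\[\sum_{i=1}^N(u_i-\bar u)^2\leq\frac\kappa{2\pi}\int_{Y(\C)}|\nabla u|^2 .\]
\end{lemma}

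\begin{proof}
Each $s_i$ is a real point, so complex conjugation preserves each signed measure $\mu_i$. Averaging $u$ under conjugation therefore keeps the numbers $u_i$ and does not increase the Dirichlet integral. So we may assume that $u$ is invariant.

For $i\neq j$ the sections $s_i,s_j$ are disjoint, and so are the supports of $\psi_i,\psi_j$. Hence $(s_i,\psi_i)\cdot(s_j,\psi_j)=0$. The projection formula then gives
\[(s_i,\psi_i)^2=(s_i,\psi_i)\cdot\pi^*(s,\psi)=(s,\psi)^2\geq-\kappa .\]
Take real numbers $a_i$ with sum zero, and apply Theorem \ref{t-hodge} to $(\sum a_is_i,\ \sum a_i\psi_i+u)$. By \eqref{e-change},
\[-\kappa\sum_ia_i^2+\sum_ia_iu_i\leq\frac1{8\pi}\int_{Y(\C)}|\nabla u|^2 .\]
The choice $a_i=(u_i-\bar u)/2\kappa$ gives the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mt-2}]
(1) Fix a ball $\Omega\subset\HH$ containing a fundamental domain of $S(\C)$ and a lift $\widetilde U$ of $U$. Let $\tilde\mu$ be the copy of $\mu$ on $\widetilde U$. The Poincar\'e inequality on $\Omega$ gives
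\begin{equation}\label{e-local}
\int_\Omega\Big(v-\int v\,\tilde\mu\Big)^2\prec\int_\Omega|\nabla v|^2
\end{equation}
for all smooth real $v$.

Let $\rho_i:\HH\to Y(\C)$ be the lift of $\HH\to S(\C)$ that sends $\widetilde U$ to $U_i$. For each $x\in\HH$, the points $\rho_1(x),\dots,\rho_N(x)$ run once through a fibre of $\pi$. So the maps $\rho_i|_\Omega$ cover $Y(\C)$ with total multiplicity between $1$ and $C$. By \eqref{e-local} and Lemma \ref{l-poincare},
\begin{align*}
\int_{Y(\C)}(u-\bar u)^2&\leq\sum_i\int_\Omega(u\circ\rho_i-\bar u)^2\\
&\prec\sum_i\int_\Omega|\nabla(u\circ\rho_i)|^2+\sum_i(u_i-\bar u)^2\prec\int_{Y(\C)}|\nabla u|^2 .
\end{align*}
If $u$ has mean zero for the hyperbolic area, the left side is at least $\int u^2$. Hence $\lambda_1(Y)\geq c$. We may take $c\leq\frac14$.

(2) Let $N_n\to\infty$ be the degrees, and write $G_n=G_{Y_n}$. The groups $\Gamma_n=\pi_1(Y_n(\C))$ form a decreasing sequence of normal subgroups of $\pi_1(S(\C))$. By \eqref{e-G},
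\[\frac{G_n(\tau)}{N_n}=\int_{S(\C)}\sum_{\sigma\in\Gamma_n\setminus\{1\}}p_\tau(x,\sigma x)\,dx .\]
This is non-negative and non-increasing in $n$, so it converges for each $\tau$. It is bounded by $G_S(\tau)$, which is integrable on $(0,1]$ against $d\tau/\tau$.

For $\tau\geq1$ we use the spectral gap, as Naud does for random surfaces \cite{Nau23}. The heat trace of $Y_n$ at time $1$ is $\prec N_n$ by the preceding paragraph, and $p_\tau(o,o)\prec e^{-\tau/4}$. Part (1) now yields
\[|G_n(\tau)-1|\leq e^{-c(\tau-1)}\sum_{j\geq1}e^{-\lambda_j(Y_n)}+\Area(Y_n)\,p_\tau(o,o)\prec N_ne^{-c\tau}.\]
By dominated convergence in \eqref{e-det}, $\log\det(\Delta_{Y_n})/N_n$ has a finite limit.

Under a finite \'etale cover, $\overline\omega_{\mathrm{hyp}}^{\,2}$ is multiplied by the degree. So is $\log\fD$, because Bloch's formula \cite{Blo87} expresses $\mathrm{Art}_p$ as the degree of a localized Chern class of $\Omega^1$, up to sign. Theorem \ref{t-RR} therefore gives a constant $\alpha=\alpha(\cS)$ with
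\[h(Y_n)=\alpha N_n-\tfrac12\log\det(\Delta_{Y_n})+\tfrac12\log N_n+O(1).\]
Since $g(Y_n)=1+(g_0-1)N_n$, both limits exist.
\end{proof}

\section{Proof of Theorem \ref{mt-1}}\label{s-mt1}
Now let $\cS$ be the surface of Keller and Pagano, and let $\cY\to\cS$ be one of its connected \'etale covers, of degree $N$. By the \emph{zero divisor} of a section of a line bundle we mean its divisor on the generic fibre.

If $e\geq2g_0+1$, then $\cO_S(es)$ is very ample. Applying Bertini's theorem over $\Q$ and clearing denominators, we obtain the following fact.
\begin{enumerate}
\item[$(*)$] For $e\geq2g_0+1$, some section in $H^0(\cS,\cO_\cS(es))$ has a reduced zero divisor that avoids $s$ and any given finite subset of $S(\C)$.
\end{enumerate}

\subsection{Estimates for double covers}
Let $D=\sum_id_is_i$ be a non-zero divisor with $0\leq d_i\leq d$. Let $f\in H^0(\cY,\cO_\cY(2D))$ be a section with reduced zero divisor. We also regard $f$ as a rational function. The double cover $Z$ of $Y$ defined by $z^2=f$ has $2\deg D$ branch points, so it is geometrically connected and
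\begin{equation}\label{e-genus}
g(Z)=1+2(g_0-1)N+\deg D .
\end{equation}
Give the lattice $\Lambda_D=H^0(\cY,\omega_\cY(D))$ the norm
\[\|\eta\|_f^2=\int_{Y(\C)}\frac{|\eta|^2}{|f|}.\]

\begin{lemma}\label{l-double}
In this situation the following hold.
\begin{enumerate}
\item If $|t^{2d}f|\leq R$ on every $U_i$, then $h(Z)\prec_{d,R}N$.
\item We have $\log\covol(\Lambda_D,\|\cdot\|_f)\prec_dN$.
\end{enumerate}
\end{lemma}

\begin{proof}
The scheme $\cZ=\Spec_\cY\big(\cO_\cY\oplus\cO_\cY(-D)z\big)$ is a model of $Z$. Locally it is a hypersurface in the affine line over $\cY$, so it is a local complete intersection. By adjunction, $\omega_\cZ$ is $\frac1{2z}$ times the pullback of $\omega_\cY(D)$. Hence
\[H^0(\cZ,\omega_\cZ)=\tfrac12H^0(\cY,\omega_\cY)\oplus\tfrac1{2z}\Lambda_D .\]
The covering involution acts by opposite signs on the two summands, so they are orthogonal, and
\[\Big\|\frac{\eta_0}2+\frac{\eta_1}{2z}\Big\|^2=\frac12\big(\|\eta_0\|^2+\|\eta_1\|_f^2\big).\]
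It follows that
\begin{equation}\label{e-double}
h(\cZ)=h(Y)-\log\covol(\Lambda_D,\|\cdot\|_f)+\frac{g(Z)}2\log2 .
\end{equation}

Under the hypothesis of (1) we have $\|\eta\|_f^2\geq R^{-1}\|\eta\|_d^2$. So (1) follows from \eqref{e-double}, Proposition \ref{p-covol} and $h(Z)\leq h(\cZ)$. For (2), insert into \eqref{e-double} the upper bound \eqref{e-hY} for $h(Y)$ and the lower bound \eqref{e-compare} for $h(\cZ)$.
\end{proof}

\subsection{Small functions with a prescribed number of leading terms}
Put $b=5g_0+1$. Fix a Hermitian metric on $\cO_S(bs)$, and let $\|\cdot\|_\infty$ be the supremum norm for its pullback to $\cO_Y(bF)$. For $\phi\in H^0(\cY,\cO_\cY(bF))$, let $c_i(\phi)\in\Z$ be the coefficient of $t^{-b}$ in the expansion at $s_i$.

\begin{proposition}\label{p-small}
For every integer $w$ with $N/5<w<4N/5$ there is $\phi\in H^0(\cY,\cO_\cY(bF))$ such that
\[\|\phi\|_\infty\prec1\qquad\text{and}\qquad\#\{i:\ c_i(\phi)\neq0\}=w .\]
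\end{proposition}

\begin{proof}
\emph{Step 1: a lattice of small covolume.} Put $m_0=g_0+1$, and fix $Q\in H^0(\cS,\cO_\cS(2m_0s))$ as in $(*)$. Its zero divisor stays reduced on $Y$, as $\pi$ is \'etale. By Riemann--Roch, the lattice $\Lambda=H^0(\cY,\omega_\cY(m_0F))$ has rank $n=2g_0N$. By Lemma \ref{l-double}(2),
\[\covol(\Lambda,\|\cdot\|_Q)\leq e^{CN}.\]

The bundle $\omega_S^{-1}(4g_0s)$ has degree $2g_0+2$, so it has no base points. Fix $\theta\in H^0(\cS,\omega_\cS^{-1}(4g_0s))$ whose zero divisor avoids $s$. For $\eta\in\Lambda_\R$, the product $\theta\eta$ is a section of $\cO(bF)$. Let $J(\eta)\in\R^{(b+1)N}$ list its coefficients of $t^{-b},\dots,t^{-1},t^0$ at all the $s_i$.

Then $J(\Lambda)\subset\Z^{(b+1)N}$. The map $J$ is injective, since $J(\eta)=0$ means that the function $\theta\eta$ has no poles and vanishes on $F$. Both $t^{4g_0}\theta$ and $t^{2m_0}Q$ are holomorphic on $U$, so the Euclidean norm satisfies $|J(\eta)|\prec\|\eta\|_{m_0}\prec\|\eta\|_Q$. Therefore
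\begin{equation}\label{e-J}
\covol J(\Lambda)\leq e^{CN}.
\end{equation}

\emph{Step 2: a large code.} Consider the linear map
\[\ell:\Lambda_\R\to\R^N,\qquad\ell(\eta)=\big(c_i(\theta\eta)\big)_{i=1}^N .\]
It is surjective, because $H^1(Y,\omega_Y((m_0-1)F))=0$ and $\theta$ does not vanish at the points of $F$.

Let $T\geq1$ be an integer, put $q=2T+1$, and let $\mathcal B$ be the set of $\eta\in\Lambda$ with $J(\eta)\in[-T,T]^{(b+1)N}$. By \eqref{e-cube} and \eqref{e-J},
\[\#\mathcal B\geq T^ne^{-CN}\geq q^n3^{-n}e^{-CN}.\]
The image under $J$ of a fibre of $\ell$ is an affine subspace of dimension $n-N$. It projects injectively to some set of $n-N$ coordinates. So each fibre contains at most $q^{n-N}$ elements of $\mathcal B$, and
\[\#\ell(\mathcal B)\geq q^Ne^{-C_1N}\]
with $C_1$ independent of $T$ and $\cY$.

Fix $T$ once and for all so that $q^{\delta_0}>e^{C_1}$. Then Theorem \ref{t-KL} applies to $\ell(\mathcal B)\subset\{-T,\dots,T\}^N$. It gives $\eta,\eta'\in\mathcal B$ whose images are at Hamming distance $w$. The function $\phi=\theta(\eta-\eta')$ has exactly $w$ non-zero coefficients $c_i(\phi)$. All its coefficients of $t^{-b},\dots,t^0$ lie in $[-2T,2T]$.

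\emph{Step 3: the supremum norm.} Let $P_i$ be the sum of the terms of degree at most $0$ in the expansion of $\phi$ at $s_i$. By Step 2, $|P_i|\leq C_2$ for $r\leq|t|\leq2r$.

Remove from $Y(\C)$ the $N$ discs $\{|t|<r\}$, and let $H$ be the maximum of $|\phi|$ on what remains. By the maximum principle it is attained on the circle $|t|=r$ in some $U_i$. The function $\phi-P_i$ is holomorphic on $U_i$, vanishes at $t=0$, and is bounded by $H+C_2$ on $|t|=2r$. The Schwarz lemma gives
\[H\leq C_2+\tfrac12(H+C_2),\]
that is, $H\leq3C_2$. On the removed discs we have $|t^b\phi|\leq r^bH$. Hence $\|\phi\|_\infty\prec1$.
\end{proof}

\subsection{Separating the zeros}
By $(*)$, fix $A_1,\dots,A_4\in H^0(\cS,\cO_\cS((b-1)s))$ whose zero divisors $B_1,\dots,B_4$ are reduced, pairwise disjoint and disjoint from $s$. As a section of $\cO_\cS(bs)$, the function $A_j$ has the reduced zero divisor $B_j+s$. Fix local coordinates at the points of the $B_j$, and lift them to $Y(\C)$.

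\begin{lemma}\label{l-zeros}
There are constants $R,M_0\geq1$, independent of $\cY$, with the following property. Let $\phi$ be given by Proposition \ref{p-small}, let $M\geq M_0$, and let $1\leq j\leq4$. Then the section $MA_j+\phi$ of $\cO_Y(bF)$ has one simple zero in the coordinate disc of radius $R/M$ around each point of $\pi^{-1}(B_j+s)$, and no other zeros. The coordinate $\zeta_i$ of the zero near $s_i$ satisfies
\[\zeta_i=0\ \text{ if }c_i(\phi)=0,\qquad\frac1{RM}\leq|\zeta_i|\leq\frac RM\ \text{ if }c_i(\phi)\neq0 .\]
\end{lemma}

\begin{proof}
Once $M$ is large in terms of $R$, the discs are disjoint. The zeros of $A_j$ are simple, so on the boundaries of the discs the pointwise norm of $MA_j$ is at least $R/C$. For $R$ large this exceeds $\|\phi\|_\infty$. By Rouch\'e's theorem, each disc contains exactly one zero. There are $bN=\deg(bF)$ discs, so these are all the zeros.

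On $U_i$, the holomorphic function $t^b(MA_j+\phi)$ takes the value $c_i(\phi)$ at $t=0$. This settles the case $c_i(\phi)=0$. By Cauchy's estimate its derivative is $\prec M$ in absolute value on $|t|\leq r$. So if the integer $c_i(\phi)$ is not zero, then $1\leq|c_i(\phi)|\leq CM|\zeta_i|$, with $C$ independent of $R$. It suffices to take $R\geq C$.
\end{proof}

For each of the finitely many integers $m$ with $g_0+1\leq m\leq14g_0+1$, use $(*)$ to fix $Q_m\in H^0(\cS,\cO_\cS(2ms))$ whose zero divisor is reduced and avoids $s,B_1,\dots,B_4$. Then fix integers $M_1,\dots,M_4\geq M_0$ with $M_{j+1}>R^2M_j$. We take $M_1$ so large that the discs of radius $R/M_1$ around the points of $s+B_1+\dots+B_4$ are disjoint and contain no zero of any $Q_m$. None of these choices depends on $\cY$.

\begin{proposition}\label{p-curve}
Let $m,w,w'$ be integers with $g_0+1\leq m\leq14g_0+1$ and $N/5<w,w'<4N/5$. There is a curve $Z$ over $\Q$ with a rational point such that
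\[g(Z)=1+(12g_0-2+m)N+w+w'\qquad\text{and}\qquad h(Z)\prec N .\]
\end{proposition}

\begin{proof}
Take $\phi$ and $\phi'$ from Proposition \ref{p-small} for $w$ and $w'$. Put $d=m+2b$ and
\[f=Q_m\,(M_1A_1+\phi)(M_2A_2+\phi)(M_3A_3+\phi')(M_4A_4+\phi') .\]
This is a section of $\cO_\cY(2dF)$, and $|t^{2d}f|\prec1$ on every $U_i$.

Each of the five factors has simple zeros. By Lemma \ref{l-zeros} and the choice of $M_1$, two factors can share a zero only near some $s_i$. There the non-zero numbers $\zeta_i$ belonging to different factors have different absolute values, because $R/M_{j+1}<1/(RM_j)$. So all zeros of $f$ outside $F$ are simple. At $s_i$ the section $f$ vanishes to order exactly $2e_i$, where $e_i\in\{0,1,2\}$ counts how many of $c_i(\phi)$ and $c_i(\phi')$ are zero.

Set $D=dF-\sum_ie_is_i$. Since $\cY$ is regular, $f$ belongs to $H^0(\cY,\cO_\cY(2D))$. As a section of this bundle it has a reduced zero divisor disjoint from $F$. Also
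\[\deg D=(d-2)N+w+w'=(10g_0+m)N+w+w'.\]

Let $a$ be the first non-zero coefficient of $f$ at $s_1$. It is an integer, and $|a|\prec1$ by Cauchy's estimate. Let $Z$ be the double cover $z^2=af$. The function $af$ has even order at $s_1$ and leading coefficient $a^2$, so the two points of $Z$ above $s_1$ are rational. The genus of $Z$ is given by \eqref{e-genus}. Since $d\prec1$, Lemma \ref{l-double}(1) gives $h(Z)\prec N$.
\end{proof}

\subsection{Endgame} It remains to check that Proposition \ref{p-curve} reaches every large genus.

\begin{proof}[Proof of Theorem \ref{mt-1}]
For the finitely many $g\leq52g_0$ we take $y^2=x^{2g+1}+1$ and enlarge $C$. Let $g>52g_0$. There is a power of two $N\geq4$ with
\[13g_0\leq\frac{g-1}N<26g_0 ,\]
and the theorem of Keller and Pagano provides a cover $\cY\to\cS$ of this degree. Write
\[g-1=kN+\nu,\qquad k\in\Z,\quad\frac N2\leq\nu<\frac{3N}2 .\]
Then $13g_0-1\leq k\leq26g_0-1$. So $m=k-12g_0+2$ lies between $g_0+1$ and $14g_0+1$. The integers $w=\lfloor\nu/2\rfloor$ and $w'=\lceil\nu/2\rceil$ lie in $[N/4,3N/4]$.

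Proposition \ref{p-curve} now gives a curve $X$ over $\Q$ with a rational point, of genus $1+kN+\nu=g$, such that
\[\hF(X)\leq h(X)\prec N\leq g .\]
By Proposition \ref{p-noether}, $\omega_a^2(X)+\log\fD(X)\prec g$. Both terms are non-negative by \eqref{e-lower} and \eqref{e-cond}, so each of them is $\prec g$. Finally $\log\fN(X)\leq\log\fD(X)$ by \eqref{e-cond}.
\end{proof}

\begin{thebibliography}{Wil26b}

\bibitem[Blo87]{Blo87}
S. Bloch, \emph{Cycles on arithmetic schemes and Euler characteristics of curves}, Proc. Sympos. Pure Math. \textbf{46}, Part 2 (1987), 421--450.

\bibitem[Bos96]{Bos96}
J.-B. Bost, \emph{Arakelov geometry of abelian varieties}, Conference on Arithmetical Geometry, Max-Planck-Institut f\"ur Mathematik, Bonn, no. 96-51 (1996).

\bibitem[Bos99]{Bos99}
J.-B. Bost, \emph{Potential theory and Lefschetz theorems for arithmetic surfaces}, Ann. Sci. \'Ecole Norm. Sup. \textbf{32} (1999), 241--312.

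\bibitem[Bos01]{Bos01}
J.-B. Bost, \emph{Algebraic leaves of algebraic foliations over number fields}, Publ. Math. IH\'ES \textbf{93} (2001), 161--221.

\bibitem[BC22]{BC22}
J.-B. Bost and F. Charles, \emph{Quasi-projective and formal-analytic arithmetic surfaces}, arXiv:2206.14242.

\bibitem[Che26]{Che26}
P. Chenal, \emph{A proper arithmetic surface with infinite \'etale fundamental group}, arXiv:2610.05972.

\bibitem[Del87]{Del87}
P. Deligne, \emph{Le d\'eterminant de la cohomologie}, Contemp. Math. \textbf{67} (1987), 93--177.

\bibitem[Fal84]{Fal84}
G. Faltings, \emph{Calculus on arithmetic surfaces}, Ann. of Math. \textbf{119} (1984), 387--424.

\bibitem[GR14]{GR14}
\'E. Gaudron and G. R\'emond, \emph{Th\'eor\`eme des p\'eriodes et degr\'es minimaux d'isog\'enies}, Comment. Math. Helv. \textbf{89} (2014), 343--403.

\bibitem[GS92]{GS92}
H. Gillet and C. Soul\'e, \emph{An arithmetic Riemann--Roch theorem}, Invent. Math. \textbf{110} (1992), 473--543.

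\bibitem[Hri85]{Hri85}
P. Hriljac, \emph{Heights and Arakelov's intersection theory}, Amer. J. Math. \textbf{107} (1985), 23--38.

\bibitem[KL17]{KL17}
P. Keevash and E. Long, \emph{Frankl--R\"odl-type theorems for codes and permutations}, Trans. Amer. Math. Soc. \textbf{369} (2017), 1147--1162; numbering as in arXiv:1402.6294.

\bibitem[KP26]{KP26}
T. Keller and C. Pagano, \emph{Golod--Shafarevich for arithmetic surfaces}, arXiv:2610.06461.

\bibitem[Liu94]{Liu94}
Q. Liu, \emph{Conducteur et discriminant minimal de courbes de genre 2}, Compositio Math. \textbf{94} (1994), 51--79.

\bibitem[May14]{May14}
H. Mayer, \emph{Self-intersection of the relative dualizing sheaf on modular curves $X_1(N)$}, J. Th\'eor. Nombres Bordeaux \textbf{26} (2014), 111--161.

\bibitem[Mes86]{Mes86}
J.-F. Mestre, \emph{Formules explicites et minorations de conducteurs de vari\'et\'es alg\'ebriques}, Compositio Math. \textbf{58} (1986), 209--232.

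\bibitem[MB89]{MB89}
L. Moret-Bailly, \emph{La formule de Noether pour les surfaces arithm\'etiques}, Invent. Math. \textbf{98} (1989), 491--498.

\bibitem[Nau23]{Nau23}
F. Naud, \emph{Determinants of Laplacians on random hyperbolic surfaces}, J. Anal. Math. \textbf{151} (2023), 265--291.

\bibitem[Sai88]{Sai88}
T. Saito, \emph{Conductor, discriminant, and the Noether formula of arithmetic surfaces}, Duke Math. J. \textbf{57} (1988), 151--173.

\bibitem[Sar87]{Sar87}
P. Sarnak, \emph{Determinants of Laplacians}, Comm. Math. Phys. \textbf{110} (1987), 113--120.

\bibitem[TV02]{TV02}
M. A. Tsfasman and S. G. Vl\u adu\c t, \emph{Infinite global fields and the generalized Brauer--Siegel theorem}, Mosc. Math. J. \textbf{2} (2002), 329--402.

\bibitem[Vaa79]{Vaa79}
J. D. Vaaler, \emph{A geometric inequality with applications to linear forms}, Pacific J. Math. \textbf{83} (1979), 543--553.

\bibitem[Wil17]{Wil17}
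R. Wilms, \emph{New explicit formulas for Faltings' delta-invariant}, Invent. Math. \textbf{209} (2017), 481--539.

\bibitem[Wil26a]{Wil26a}
R. Wilms, \emph{On the Faltings height of the curve $y^2=x^n-1$}, arXiv:2601.15271.

\bibitem[Wil26b]{Wil26b}
R. Wilms, \emph{A uniform lower bound for the Zhang--Kawazumi invariant and applications to the Bogomolov conjecture}, arXiv:2609.35736.

\bibitem[YY80]{YY80}
P. C. Yang and S.-T. Yau, \emph{Eigenvalues of the Laplacian of compact Riemann surfaces and minimal submanifolds}, Ann. Scuola Norm. Sup. Pisa \textbf{7} (1980), 55--63.

\bibitem[Zha93]{Zha93}
S. Zhang, \emph{Admissible pairing on a curve}, Invent. Math. \textbf{112} (1993), 171--193.

\end{thebibliography}

\end{document}
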